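\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\Ex}{\mathop{\mathbb{E}}\nolimits}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}[2]{D(#1\,\|\,#2)}
\newcommand{\cc}[1]{\textnormal{\textsf{#1}}}
\newcommand{\qRNC}{\cc{quasi-RNC}}
\newcommand{\Hull}{\textnormal{\textsc{Hull}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\title{Parallel hardness of counting and sampling matroid bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

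\begin{document}

\begin{abstract}
  We show that approximately counting the bases of a binary matroid, given by a matrix with $n$ columns,
  is hard for \cc{P} under randomised parallel reductions of quasi-polynomial size, even within a factor of $2^{n^{1-\eps}}$.
  The same holds for sampling an almost uniform basis, and both results extend to every finite field, to the rationals, and to gammoids.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a matrix over a field $\F$, with columns indexed by $[n]=\{1,\dots,n\}$.
The \emph{matroid} of $A$ has the independent sets
\begin{align*}
  \I=\{I\subseteq[n]\mid \text{the columns in $I$ are linearly independent}\}.
\end{align*}
The maximal independent sets are its \emph{bases}, and we write $\B$ for the set of bases.
The matroid is \emph{binary} if $\F=\F_2$.

Finding one basis is easy even in parallel.
Matrix rank is in \cc{NC} \citep{Mul87}, so we may compute the ranks of all prefixes of $A$ at once and keep the columns at which the rank increases.
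Approximating $|\B|$ and sampling an almost uniform basis are possible in polynomial time.
This is a theorem of \citet{ALOV19}, who proved that the bases-exchange walk mixes rapidly for every matroid,
and so obtained a fully polynomial-time randomised approximation scheme (FPRAS).
Their algorithm exchanges one element at a time.
It is natural to ask whether some other algorithm can do the same job in polylogarithmic parallel time.

For \emph{regular} matroids, which are those representable over every field, the answer is yes.
Given a totally unimodular representation, $|\B|$ is a determinant.
\citet{AHSS21} sampled weighted spanning trees in \cc{RNC} and asked for an extension to regular matroids.
This is provided by the parallel samplers for determinantal distributions of \citet{AHLVXY23} and \citet{ACV24}.
These samplers rely on exact counting, and to our knowledge the question has remained open for binary matroids and for linear matroids in general.

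We give a negative answer, under the assumption that some problem in \cc{P} is inherently sequential.
A \qRNC{} algorithm is a randomised parallel algorithm that runs in polylogarithmic time on quasi-polynomially many processors.
In particular, every \cc{RNC} algorithm is one.
The following theorem is part of Corollary~\ref{cor:counting}.

\begin{theorem}\label{thm:main}
  Fix a finite field $\F$ and $0<\eps<1$.
  Unless $\cc{P}\subseteq\qRNC$, no \qRNC{} algorithm approximates the number of bases of the matroid of a given matrix over $\F$ within a factor of $2^{n^{1-\eps}}$.
\end{theorem}

The exponent is essentially optimal, since a factor of $2^n$ is trivial.
Our proof also applies to the number of independent sets, and to gammoids.
For gammoids the reduction is deterministic, and it shows that an approximation in polylogarithmic space would imply $\cc{EXP}=\cc{PSPACE}$.
The full statements are in Section~\ref{sec:main}.

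Rapid mixing is an obstacle to any direct simulation of a circuit.
Bases are connected by single exchanges, so they cannot be forced to spell out consistent computations.
We encode the computation in the \emph{statistics} of a typical basis instead.
The ground set consists of many blocks, and independence is governed by a chain of convex constraints on the numbers of elements taken from these blocks.
The logarithm of $|\B|$ is then close to the value of an entropy maximisation problem.
We write the coefficients of a linear program into small shifts of the constraints, and repeat this pattern periodically along the chain.
The key step, Lemma~\ref{lem:multipliers}, shows that a solution of the program makes a certain explicit distribution almost optimal, with an error independent of the number of repetitions.
If the program has no solution, then a separating hyperplane gives an entropy gain that grows with the number of repetitions.
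The passage from entropy to counting is the usual change of measure from large deviation theory \citep[see, e.g.,][Chapter 11]{CT06}.

Earlier lower bounds in this area concern either oracles or particular algorithms.
\citet{KUW88} showed that finding a basis takes $\widetilde\Omega(n^{1/3})$ rounds of polynomially many independence queries.
This has no analogue for a given matrix, where finding a basis is in \cc{NC}.
\citet{AGR24} proved a bound of the same order for sampling from an arbitrary distribution with a counting oracle.
\citet{MVV87} asked whether a random perfect matching can be generated in parallel,
and \citet{Ten95} gave negative evidence based on the hardness of following a given run of a Markov chain.
The hardness result closest to ours is that of \citet{KRR16}, who showed that approximating a linear program over a fixed polyhedron is hard for \cc{P} under polylogarithmic-space reductions.
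Our starting point, Proposition~\ref{prop:hull}, is a statement of the same kind, and it is the only step with a quasi-polynomial increase in size.
Our contribution is the reduction from it to matroids.

In our construction, a single random basis already reveals the answer.
This gives the following.

\begin{corollary}\label{cor:sampling}
  Fix a finite field $\F$.
  Unless $\cc{P}\subseteq\qRNC$, no \qRNC{} algorithm, given a matrix over $\F$, samples from a distribution within total variation distance $1/4$ of the uniform distribution on $\B$.
  The same holds with $\I$ in place of $\B$, and for rational matrices and gammoids.
\end{corollary}

In particular, under the same assumption the bases-exchange walk has no fast parallel simulation, in contrast with the single-site dynamics treated by \citet{LY22}.

Several questions remain.
An FPRAS is now known for the common bases of two matroids \citep{OAI26,CL26}.
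Taking the two matroids to be equal, our hardness results apply to this problem too.
However, they do not cover bipartite perfect matchings, which are the common bases of two partition matroids, so the question of \citet{MVV87} is not resolved here.
It would also be interesting to know whether the bases of a binary matroid can be sampled in parallel time $n^{1-c}$ with polynomial work, for some $c>0$.

Section~\ref{sec:prelim} collects the background that we need.
Section~\ref{sec:main} describes the construction and states the results in full.
In Section~\ref{sec:entropy} we estimate the number of bases, and in Section~\ref{sec:sampling} we treat sampling.
Appendix~\ref{sec:hull} contains the proof of Proposition~\ref{prop:hull}.

\section{Preliminaries}\label{sec:prelim}

This section fixes our conventions on parallel algorithms, relative entropy, and matroids.
Logarithms are natural unless a base is shown, and $u_+=\max\{u,0\}$.

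\subsection{Parallel algorithms}

Formally, a \qRNC{} algorithm is a family of Boolean circuits of bounded fan-in, polylogarithmic depth and quasi-polynomial size.
The circuits have access to random bits and are constructible in polylogarithmic space.
We use the same name for the class of languages that such algorithms decide with error at most $1/3$.
These algorithms are closed under composition, and they compute every function that is computable in polylogarithmic space \citep{Bor77}.
An algorithm \emph{approximates $Z$ within a factor of $\alpha$} if, with probability at least $3/4$, it outputs an integer in $[Z/\alpha,\alpha Z]$.

We reduce from a promise version of membership in a convex hull.

\begin{definition}
  An instance of \Hull{} consists of an integer $W$, a matrix $U\in\{0,\dots,W\}^{W\times W}$, and a vector $b\in\{0,\dots,W\}^W$.
  It is promised to be of one of two kinds, and the task is to decide which.
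  \begin{itemize}
    \item It is \emph{inside} if there is a probability vector $x$ with $\sum_a x_aU_{aj}=b_j$ for all $j$.
    \item It is \emph{outside} if there is $z\in[-1,1]^W$ with $\sum_jz_j=0$, $Uz\le0$, and $\langle b,z\rangle\ge1/W$.
  \end{itemize}
\end{definition}

\begin{proposition}\label{prop:hull}
  Every language in \cc{P} reduces to \Hull{} by a map computable in polylogarithmic space.
\end{proposition}

All asymptotic notation in Sections~\ref{sec:main}--\ref{sec:sampling} refers to $W\to\infty$ and is uniform over instances.
We assume throughout that $W$ is sufficiently large.

\subsection{Relative entropy}

For distributions $\mu$ and $\nu$ on a finite set $\Omega$, the relative entropy is $\KL{\mu}{\nu}=\Ex_\mu\log(\mu/\nu)$.
It is additive over product distributions, and $\log u\le u-1$ gives
\begin{align}\label{eqn:chi}
  \KL{\mu}{\nu}\le\sum_{\omega\in\Omega}\frac{(\mu(\omega)-\nu(\omega))^2}{\nu(\omega)}.
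\end{align}
Suppose that $\nu$ has full support and $\mu=\nu e^{-\gamma Q}/\Lambda$, where $Q:\Omega\to\mathbb{R}$, $\gamma>0$, and $\Lambda$ is the normalising constant.
Then $\KL{\mu}{\nu}=-\gamma\Ex_\mu Q-\log\Lambda$, and so
\begin{align}\label{eqn:tilt}
  e^{-\gamma(Q-\Ex_\mu Q)}\,\nu=e^{-\KL{\mu}{\nu}}\,\mu.
\end{align}
Taking logarithms and averaging over any other distribution $\mu'$, we get
\begin{align}\label{eqn:three-point}
  \KL{\mu'}{\nu}=\KL{\mu}{\nu}+\KL{\mu'}{\mu}-\gamma\left(\Ex_{\mu'}Q-\Ex_\mu Q\right).
\end{align}

\subsection{Matroids}\label{sec:matroids}

We write $\M=(E,\I)$ for a matroid, $n=|E|$ for its size, and $\B$ for its set of bases.
See \citet{Oxl11} for background.
Besides matroids of matrices, we consider \emph{gammoids}.
A gammoid is given by a directed graph, a set $E$ of vertices, and a set of sinks.
A subset of $E$ is independent if it can be linked to distinct sinks by vertex-disjoint paths.
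Both classes are closed under direct sums, which multiply $|\B|$ and $|\I|$.

Our gammoids have three layers: arcs go from $E$ to a set of \emph{ports}, and from the ports to the sinks.
Such a gammoid is easy to represent over $\mathbb{Q}$.
Put a separate indeterminate on each arc, and multiply the two resulting biadjacency matrices.
By the Cauchy--Binet formula, a minor of the product is a non-zero polynomial exactly when its columns can be linked to its rows.
Now substitute independent uniform integers from $[4^n]$.
By the Schwartz--Zippel lemma and a union bound, the result represents the gammoid with probability at least $1-2n2^{-n}$.

Over a finite field we use random matrices, which have almost full rank.
For a matrix $H$ and a set $S$ of its columns, let
\begin{align*}
  X_h(S,H)=|S|-\operatorname{rank}\left(\text{the submatrix of $H$ with rows $[h]$ and columns $S$}\right).
\end{align*}
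In particular, $X_0(S,H)=|S|$.

\begin{lemma}\label{lem:nullity}
  Let $H$ be a uniformly random matrix over a finite field, and let $|S|=y$.
  Then $\xi=X_h(S,H)-(y-h)_+$ is a non-negative integer, and $\Ex\xi\le\Ex\xi^2\le2^{1-|y-h|}$.
\end{lemma}
\begin{proof}
  Let $q$ be the size of the field.
  Since $\xi$ is $\min\{y,h\}$ minus the rank, it is the dimension of the kernel of a uniformly random linear map from $\F^{\min\{y,h\}}$ to $\F^{\max\{y,h\}}$.
  Counting the non-zero vectors in this kernel gives $\Ex(q^\xi-1)\le q^{-|y-h|}$.
  Finally, $\xi^2\le2(2^\xi-1)$ for all integers $\xi\ge0$.
\end{proof}

\section{Main results}\label{sec:main}

Let $(W,U,b)$ be an instance of \Hull.
We construct two matroids from it: the matroid of a random matrix over a fixed finite field $\F$, and a gammoid.
The parameters, which we have not optimised, are
\begin{align*}
  d=3W^2,\quad m=3W^{28},\quad K=W^{27},\quad N=W^{600},\quad s=W^{400},\quad \gamma=m^{-3},\quad \tau=\frac{\gamma^2W^6}{10}.
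\end{align*}
Notice that $N\tau=\Theta(W^{438})$, and so
\begin{align}\label{eqn:scales}
  s\log W=o(N\tau).
\end{align}
The ground set is $E=[N]\times[W]\times[m]$.
We think of it as $N$ \emph{groups}, each consisting of $W$ \emph{blocks} of size $m$.
For $k\in[K]$, let $a(k)\in[W]$ be congruent to $k$ modulo $W$.
The matrix $U$ enters through the thresholds
\begin{align*}
  h_{0j}=0,\qquad h_{kj}=3Wk-U_{a(k)j}\qquad\text{for $k\in[K]$, $j\in[W]$}.
\end{align*}
For each $j$ they are strictly increasing in $k$ and at most $m$.

A \emph{state} of a group is a tuple $\omega=(S_j,H_j)_{j\in[W]}$ with $S_j\subseteq[m]$ and $H_j\in\F^{m\times m}$.
Let $\nu$ be the uniform distribution on states.
For $0\le k\le K$, define
\begin{align*}
  f_k(\omega)=\sum_{j\in[W]}X_{h_{kj}}(S_j,H_j).
\end{align*}
For the gammoid, we omit the matrices $H_j$ and put $X_h(S)=(|S|-h)_+$, so that the conclusion of Lemma~\ref{lem:nullity} holds with $\xi=0$.
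In both cases $Wm\ge f_0\ge\dots\ge f_K\ge0$.

The vector $b$ enters through the function
\begin{align*}
  Q(\omega)=\sum_{j\in[W]}Q_j(|S_j|),\qquad\text{where}\quad Q_j(y)=\frac{y(y+d+2b_j)}{2d}.
\end{align*}
Let $\mu=\nu e^{-\gamma Q}/\Lambda$ be the corresponding tilt of $\nu$, and let
\begin{align*}
  \Phi=Wm\log2-\KL{\mu}{\nu}.
\end{align*}
Under $\mu$, all the $S_j$ and $H_j$ are independent, the $H_j$ are uniform, and $\Phi$ is the entropy of $(S_j)_{j\in[W]}$.
Since $0\le\gamma Q\le W/m$, we have $\mu/\nu=1+o(1)$ everywhere.

Choose integer \emph{capacities} $c_0\ge\dots\ge c_K\ge c_{K+1}=0$ such that
\begin{align}\label{eqn:capacities}
  \left|c_k-N\Ex_\mu f_k-3s\right|\le2\qquad\text{for $0\le k\le K$}.
\end{align}
We use $c_0$ rows, or sinks, divided into \emph{levels} $1,\dots,K+1$.
Level $k$ has $c_{k-1}-c_k$ of them, so exactly $c_k$ have level greater than $k$.
\begin{itemize}
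  \item \emph{The matrix.}
    For each block $(i,j)$, draw a uniform matrix $H_{ij}\in\F^{m\times m}$.
    A row of $A$ of level $k\le K$ is, on each block $(i,j)$, a uniformly random linear combination of the first $h_{kj}$ rows of $H_{ij}$.
    A row of level $K+1$ is uniform in $\F^E$.
    All of these choices are independent.
  \item \emph{The gammoid.}
    Each block $(i,j)$ has $m$ ports of its own, and every element of the block is joined to all of them.
    The $t$-th port is joined to all sinks of level $K+1$, and to all sinks of each level $k\le K$ with $t\le h_{kj}$.
\end{itemize}

\begin{theorem}\label{thm:main-complete}
  Let $\M$ be either of these matroids.
  With probability $1-o(1)$, the following hold:
  \begin{itemize}
    \item if the instance is inside, then $e^{N(\Phi-\tau)}\le|\B|\le|\I|\le e^{N(\Phi+\tau)}$;
    \item if the instance is outside, then $|\I|\ge|\B|\ge e^{N(\Phi+4\tau)}$.
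  \end{itemize}
\end{theorem}

We prove Theorem~\ref{thm:main-complete} in Section~\ref{sec:entropy}.
The gammoid is not random, so in that case the bounds hold for all large $W$.

Let us check that the construction is efficient.
Under $\mu$, the law of $|S_j|$ is proportional to $\binom my e^{-\gamma Q_j(y)}$.
A uniform $h\times y$ matrix over a field of size $q$ has rank $\rho\le\min\{h,y\}$ with probability
\begin{align*}
  q^{-hy}\prod_{i=0}^{\rho-1}\frac{(q^h-q^i)(q^y-q^i)}{q^\rho-q^i}.
\end{align*}
Thus $\Lambda$, $\Ex_\mu Q$ and $\Ex_\mu f_k$ are given by a bounded number of nested sums, products and quotients of explicit non-negative terms, with $W^{O(1)}$ terms in all.
Floating point arithmetic with $O(\log W)$ bits evaluates them, and hence $\Phi$, to any fixed inverse polynomial accuracy in space polylogarithmic in $W$.
This gives integers satisfying \eqref{eqn:capacities}.
Replacing each $c_k$ by $\max_{l\ge k}c_l$ makes them monotone, and it preserves \eqref{eqn:capacities} because $\Ex_\mu f_k$ is non-increasing in $k$.
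Hence the gammoid is computable in polylogarithmic space, and the matrix can be generated by a \qRNC{} algorithm.\footnote{If $q$ is odd, we generate the field elements from random bits with an overall total variation error of $o(1)$.}
Both have size polynomial in $W$.

\begin{corollary}\label{cor:counting}
  Fix $0<\eps<1$, and consider the problem of approximating $|\B|$, or $|\I|$, within a factor of $2^{n^{1-\eps}}$.
  \begin{itemize}
    \item If it has a \qRNC{} algorithm for matrices over some finite field, for rational matrices, or for gammoids, then $\cc{P}\subseteq\qRNC$.
    \item If it has a deterministic polylogarithmic-space algorithm for gammoids, then $\cc{EXP}=\cc{PSPACE}$.
  \end{itemize}
\end{corollary}
\begin{proof}
  Given an instance of \Hull, construct $\M$, and let $Z$ be the count in question.
  For rational matrices, use the random representation of the gammoid from Section~\ref{sec:matroids}.
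  Run the algorithm on the direct sum of $t=n^{\lceil1/\eps\rceil}$ identical copies of $\M$, whose count is $Z^t$.
  As $(tn)^{1-\eps}\le t$, the length of the output determines $\log Z$ up to an additive $O(1)$.
  By Theorem~\ref{thm:main-complete}, comparing this estimate with $N(\Phi+2\tau)$ decides the instance with probability at least $3/4-o(1)$.
  The first claim now follows from Proposition~\ref{prop:hull}.

  In the second case every step is deterministic, so every language in \cc{P} is decidable in polylogarithmic space.
  Padding gives $\cc{EXP}=\cc{PSPACE}$.
\end{proof}

\section{Entropy of independent sets}\label{sec:entropy}

We treat the two constructions together; for the gammoid, all mention of matrices should be ignored.
A set $I\subseteq E$, together with the matrices $H_{ij}$, determines a state $\omega_i$ for each group $i\in[N]$.
Write
\begin{align*}
  F_k(I)=\sum_{i\in[N]}f_k(\omega_i),\qquad T(I)=\frac{\gamma}{N}\sum_{i\in[N]}\left(Q(\omega_i)-\Ex_\mu Q\right).
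\end{align*}
Our first lemma says that independence is essentially decided by the numbers $F_k(I)$.

\begin{lemma}\label{lem:independence}
  Fix the matrices $H_{ij}$ and a set $I\subseteq E$.
  \begin{enumerate}
    \item If $I$ is independent, then $F_k(I)\le c_k$ for all $0\le k\le K$.
    \item If $F_k(I)\le c_k-s$ for all $0\le k\le K$, then $I$ is independent with probability at least $1-(K+1)2^{-s}$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  We start with the matrix.
  Let $V_k$ be the space of vectors supported on $I$ whose restriction to each block $(i,j)$ is annihilated by the first $h_{kj}$ rows of $H_{ij}$.
  Then $\dim V_k=F_k(I)$ and
  \begin{align*}
    \F^I=V_0\supseteq V_1\supseteq\dots\supseteq V_K\supseteq V_{K+1}:=\{0\}.
  \end{align*}
  The rows of $A$ of level at most $k$ vanish on $V_k$.
  If $I$ is independent, then the other $c_k$ rows define an injective map on $V_k$, which proves (1).

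  For (2), let $v\in V_k\setminus V_{k+1}$.
  The products of $v$ with the $c_k$ rows of level greater than $k$ are independent and uniform in $\F$.
  Hence $Av=0$ with probability $|\F|^{-c_k}$.
  By a union bound, $I$ is dependent with probability at most $\sum_{k=0}^K|\F|^{F_k(I)-c_k}\le(K+1)2^{-s}$.

  For the gammoid, the ports of block $(i,j)$ with index $t>h_{kj}$ are exactly those whose sinks all have level greater than $k$.
  Any linking of $I$ uses at least $F_k(I)$ such ports, which proves (1).
  Conversely, send the elements of $I$ in each block to the first ports of that block.
  The neighbourhood of every port is the set of all sinks above some level.
  So Hall's condition for matching the chosen ports to the sinks reduces to the inequalities $F_k(I)\le c_k$.
  This proves (2).
\end{proof}

It follows that any distribution which respects the capacities on average contributes its entropy to $\log|\B|$.
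Call a distribution $\mu'$ on states \emph{admissible} if the following hold:
\begin{itemize}
  \item the matrices are jointly uniform and independent of the sets;
  \item $1/2\le\mu'/\nu\le2$;
  \item $\Ex_{\mu'}f_0=\Ex_\mu f_0$, and $\Ex_{\mu'}f_k\le\Ex_\mu f_k+1/N$ for all $k\in[K]$.
\end{itemize}
In particular, $\mu$ is admissible.

\begin{lemma}\label{lem:lower}
  If $\mu'$ is admissible, then with probability $1-o(1)$,
  \begin{align*}
    \log|\B|\ge N\left(Wm\log2-\KL{\mu'}{\nu}\right)-o(N\tau).
  \end{align*}
\end{lemma}
\begin{proof}
  Let $\Phi'=Wm\log2-\KL{\mu'}{\nu}$, which is the entropy of $(S_j)_{j\in[W]}$ under $\mu'$.
  Draw $I\subseteq E$, independently of $\M$, by choosing the sets of each group independently according to $\mu'$.
  Let $\pi$ be the law of $I$.
  The states $\omega_1,\dots,\omega_N$ are then independent with law $\mu'$.
  By Chebyshev's inequality,
  \begin{align*}
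    \Pr\left(|F_k(I)-N\Ex_{\mu'}f_k|>s\ \text{ for some $k$}\right)\le\frac{(K+1)N(Wm)^2}{s^2}=o(1).
  \end{align*}
  Outside this event, admissibility and \eqref{eqn:capacities} give $F_k(I)\le c_k-s$ for all $k$, and also $|I|=F_0(I)\ge c_0-5s$.
  Moreover, $\log\pi(I)$ has mean $-N\Phi'$, and its variance is at most $N$ because $1/2\le\mu'/\nu\le2$.
  Using Chebyshev's inequality again and Lemma~\ref{lem:independence}, with probability $1-o(1)$ we have
  \begin{align}\label{eqn:good}
    I\in\I,\qquad |I|\ge c_0-5s,\qquad \pi(I)\le e^{-N\Phi'+s}.
  \end{align}
  By Markov's inequality, with probability $1-o(1)$ over $\M$, the sets satisfying \eqref{eqn:good} have $\pi$-measure at least $1/2$.
  There are then at least $\frac12e^{N\Phi'-s}$ of them.

  The rank of $\M$ is at most $c_0$, so each of these sets is obtained from a basis by deleting at most $5s$ elements.
  One basis accounts for at most $(n+1)^{5s}$ of them.
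  Thus $\log|\B|\ge N\Phi'-O(s\log W)$, and \eqref{eqn:scales} finishes the proof.
\end{proof}

For an outside instance, the separating vector $z$ tells us how to improve on $\mu$.

\begin{lemma}\label{lem:outside}
  If the instance is outside, then there is an admissible $\mu'$ with $\KL{\mu'}{\nu}\le\KL{\mu}{\nu}-5\tau$.
\end{lemma}
\begin{proof}
  Choose integers $y_1<y_2$ within $2\sqrt m$ of $m/2$, both congruent to $W$ modulo $3W$, such that $y_2-y_1\ge\sqrt m$.
  Let $\mu_j$ be the law of $|S_j|$ under $\mu$.
  It is within a factor $1+o(1)$ of the binomial distribution, so $\mu_j(y_1)$ and $\mu_j(y_2)$ are $\Omega(m^{-1/2})$.
  Put $\delta=\gamma W^{-5}$, and define $\mu_j'$ by moving mass $\delta z_j$ from $y_1$ to $y_2$:
  \begin{align*}
    \mu_j'(y_1)=\mu_j(y_1)-\delta z_j,\qquad \mu_j'(y_2)=\mu_j(y_2)+\delta z_j,\qquad \mu_j'(y)=\mu_j(y)\ \text{ otherwise}.
  \end{align*}
  Under $\mu'$, let all the $S_j$ and $H_j$ be independent, with $H_j$ uniform, $|S_j|\sim\mu_j'$, and $S_j$ uniform given its size.
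  Then $\mu'/\mu=(1+O(\delta\sqrt m))^W=1+o(1)$, so the first two conditions of admissibility hold.

  Since $\sum_jz_j=0$, we have $\Ex_{\mu'}f_0=\Ex_\mu f_0$.
  For $k\in[K]$, all thresholds $h_{kj}$ lie in the interval $J_k=[3Wk-W,3Wk]$, whose distance from $y_1$ and from $y_2$ is at least $W$.
  Let $\psi(h)=(y_2-h)_+-(y_1-h)_+$.
  By Lemma~\ref{lem:nullity},
  \begin{align*}
    \Ex_{\mu'}f_k-\Ex_\mu f_k=\delta\sum_jz_j\,\psi\left(3Wk-U_{a(k)j}\right)+O(W2^{-W}).
  \end{align*}
  The function $\psi$ is affine on $J_k$, with slope $0$ or $-1$.
  As $\sum_jz_j=0$, the sum on the right is either $0$ or $(Uz)_{a(k)}\le0$.
  The error term is smaller than $1/N$, so $\mu'$ is admissible.

  It remains to compare the relative entropies.
  Using $\sum_jz_j=0$ once more,
  \begin{align*}
    \gamma\left(\Ex_{\mu'}Q-\Ex_\mu Q\right)=\frac{\gamma\delta(y_2-y_1)}{d}\langle b,z\rangle\ge\frac{\gamma^2\sqrt m}{3W^8}=\frac{\gamma^2W^6}{\sqrt3}.
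  \end{align*}
  On the other hand, \eqref{eqn:chi} gives
  \begin{align*}
    \KL{\mu'}{\mu}=\sum_j\KL{\mu_j'}{\mu_j}=O\left(W\delta^2\sqrt m\right)=O(\gamma^2W^5).
  \end{align*}
  Since $5\tau=\gamma^2W^6/2$, the lemma follows from \eqref{eqn:three-point}.
\end{proof}

For an inside instance we have to rule out every such improvement.
We do so by showing that a non-negative combination of the functions $f_k$ is very close to $Q$.
The reason is that a periodic sum of hinge functions is almost quadratic.

\begin{lemma}\label{lem:hinges}
  For $0\le h\le d$ and $0\le y\le m$,
  \begin{align*}
    \left|\sum_{t=0}^{m/d-1}(y-h-td)_+-\frac{y(y+d-2h)}{2d}\right|\le\frac d8.
  \end{align*}
\end{lemma}
\begin{proof}
  Let $u=y-h\in[-d,m]$.
  As a function of $u$ on this interval, the sum is affine between consecutive multiples of $d$, and it equals $u(u+d)/(2d)$ at these multiples.
  So it exceeds this quadratic by an amount in $[0,d/8]$.
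  Moreover,
  \begin{align*}
    \frac{u(u+d)}{2d}=\frac{y(y+d-2h)}{2d}-\frac{h(d-h)}{2d},
  \end{align*}
  and the last fraction also lies in $[0,d/8]$.
\end{proof}

\begin{lemma}\label{lem:multipliers}
  If the instance is inside, then there are $\lambda_0,\dots,\lambda_K\in[0,\gamma]$ such that the function $\Delta=\sum_{k=0}^K\lambda_kf_k-\gamma Q$ satisfies
  \begin{align*}
    \max|\Delta|=o(1),\qquad \Var_\mu(\Delta)=O(\gamma^2W^5)=o(\tau).
  \end{align*}
\end{lemma}
\begin{proof}
  Let $x$ be a probability vector with $\sum_ax_aU_{aj}=b_j$ for all $j$, and let $\bar a=\frac1W\sum_aax_a\in[0,1]$.
  Set $\lambda_0=\gamma\bar a$, and $\lambda_k=\gamma x_{a(k)}$ for $k\in[K]$.

  Fix $j$.
  The thresholds $h_{kj}$ with $a(k)=a$ are the numbers $h_{aj}+td$ for $0\le t<m/d$, where $0\le h_{aj}\le d$.
  Also $\sum_ax_ah_{aj}=d\bar a-b_j$.
  Averaging Lemma~\ref{lem:hinges} over $a\sim x$, we obtain
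  \begin{align*}
    \bar ay+\sum_{k=1}^Kx_{a(k)}(y-h_{kj})_+=\bar ay+\frac{y(y+d-2d\bar a+2b_j)}{2d}+e_j(y)=Q_j(y)+e_j(y),
  \end{align*}
  where $|e_j(y)|\le d/8$.
  Therefore, with $\xi_{kj}=X_{h_{kj}}(S_j,H_j)-(|S_j|-h_{kj})_+$,
  \begin{align}\label{eqn:Delta}
    \Delta=\gamma\sum_{j\in[W]}\left(e_j(|S_j|)+\sum_{k=1}^Kx_{a(k)}\xi_{kj}\right).
  \end{align}
  As $0\le\xi_{kj}\le m$, we have $|\Delta|\le\gamma W(d/8+Km)=o(1)$.

  Now condition on $S_j$, and let $y=|S_j|$.
  The thresholds $h_{kj}$ are distinct integers.
  By Lemma~\ref{lem:nullity} and the triangle inequality, the $L_2$ norm of $\sum_kx_{a(k)}\xi_{kj}$ is at most
  \begin{align*}
    \sum_{h\in\mathbb{Z}}2^{(1-|y-h|)/2}\le9.
  \end{align*}
  The $W$ summands in \eqref{eqn:Delta} are independent under $\mu$, so $\Var_\mu(\Delta)\le\gamma^2W(d/8+9)^2$.
\end{proof}

\begin{remark}
  The bound on $\Var_\mu(\Delta)/\gamma^2$ does not depend on the block size $m$.
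  The gain in Lemma~\ref{lem:outside}, divided by $\gamma^2$, grows like $\sqrt m$.
  This is why long blocks separate the two cases.
\end{remark}

We use the $\lambda_k$ as multipliers in a Chernoff bound.
The case $\theta=1$ below bounds $|\I|$, and the case $\theta=2$ is needed in Section~\ref{sec:sampling}.

\begin{lemma}\label{lem:upper}
  If the instance is inside and $\theta\in\{1,2\}$, then
  \begin{align*}
    \Ex\sum_{I\in\I}e^{(\theta-1)NT(I)}\le e^{N\Phi+o(N\tau)},
  \end{align*}
  where the expectation is over $\M$.
\end{lemma}
\begin{proof}
  Let $P=\sum_k\lambda_kf_k=\Delta+\gamma Q$.
  If $I$ is independent, then Lemma~\ref{lem:independence} and \eqref{eqn:capacities} give
  \begin{align*}
    \sum_{i\in[N]}\left(P(\omega_i)-\Ex_\mu P\right)=\sum_{k=0}^K\lambda_k\left(F_k(I)-N\Ex_\mu f_k\right)\le4s\gamma(K+1)\le s.
  \end{align*}
  So for every $I\subseteq E$, the indicator of $I\in\I$ is at most $\exp\left(2s-\theta\sum_i(P(\omega_i)-\Ex_\mu P)\right)$.
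  Multiply by $e^{(\theta-1)NT(I)}$, sum over all $I\subseteq E$, and average over the matrices $H_{ij}$.
  The result factorises over the groups, and we get
  \begin{align*}
    \Ex\sum_{I\in\I}e^{(\theta-1)NT(I)}
    &\le e^{2s}\left(2^{Wm}\,\Ex_\nu e^{-\theta(\Delta-\Ex_\mu\Delta)-\gamma(Q-\Ex_\mu Q)}\right)^N\\
    &=e^{2s}\left(e^{\Phi}\,\Ex_\mu e^{-\theta(\Delta-\Ex_\mu\Delta)}\right)^N\tag{by \eqref{eqn:tilt}}\\
    &\le\exp\left(2s+N\Phi+4N\Var_\mu(\Delta)\right).
  \end{align*}
  The last step uses $e^{-u}\le1-u+u^2$ for $|u|\le1$, which applies because $\max|\Delta|=o(1)$.
  Lemma~\ref{lem:multipliers} and \eqref{eqn:scales} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-complete}]
  Suppose that the instance is inside.
  The lower bound is Lemma~\ref{lem:lower} with $\mu'=\mu$.
  The upper bound follows from Lemma~\ref{lem:upper} with $\theta=1$ and Markov's inequality.

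  If the instance is outside, apply Lemma~\ref{lem:lower} to the distribution from Lemma~\ref{lem:outside}.
  With probability $1-o(1)$, this gives $\log|\B|\ge N(\Phi+5\tau)-o(N\tau)$.
\end{proof}

\section{Sampling}\label{sec:sampling}

The usual reduction from counting to sampling deletes or contracts one element at a time, so it is not a parallel reduction.
We read the answer from one sample instead.
Notice that $T(I)$ depends only on the number of elements of $I$ in each block.

\begin{lemma}\label{lem:test}
  With probability $1-o(1)$ over $\M$, the following hold for a uniformly random member $I$ of $\B$, and also for a uniformly random member $I$ of $\I$:
  \begin{itemize}
    \item if the instance is inside, then $\Pr(T(I)>2\tau)\le e^{-N\tau/2}$;
    \item if the instance is outside, then $\Pr(T(I)<3\tau)\le e^{-N\tau}$.
  \end{itemize}
\end{lemma}
\begin{proof}
  Suppose that the instance is inside.
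  By Lemma~\ref{lem:upper} with $\theta=2$, the expected number of independent sets with $T(I)>2\tau$ is at most $e^{N(\Phi-2\tau)+o(N\tau)}$.
  With probability $1-o(1)$ their number is therefore at most $e^{N(\Phi-3\tau/2)}$, while $|\I|\ge|\B|\ge e^{N(\Phi-\tau)}$ by Theorem~\ref{thm:main-complete}.

  For any instance, \eqref{eqn:tilt} gives
  \begin{align*}
    \sum_{I\subseteq E}e^{-NT(I)}=\left(2^{Wm}\,\Ex_\nu e^{-\gamma(Q-\Ex_\mu Q)}\right)^N=e^{N\Phi}.
  \end{align*}
  Hence at most $e^{N(\Phi+3\tau)}$ subsets of $E$ have $T(I)<3\tau$.
  If the instance is outside, then $|\I|\ge|\B|\ge e^{N(\Phi+4\tau)}$ with probability $1-o(1)$, which proves the second claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sampling}]
  Given an instance of \Hull, construct $\M$, passing to the random representation of the gammoid in the rational case.
  Draw one sample $I$, compute $T(I)$ with additive error at most $\tau/3$, and answer ``inside'' if the result is less than $5\tau/2$.
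  By Lemma~\ref{lem:test}, the answer is correct with probability at least $3/4-o(1)$.
  So \Hull{} has a \qRNC{} algorithm, and Proposition~\ref{prop:hull} gives $\cc{P}\subseteq\qRNC$.
\end{proof}

One step of the bases-exchange walk deletes a uniformly random element of the current basis, and then completes the remaining set to a basis uniformly at random.
For a matroid of rank $r$, this walk is within total variation distance $1/8$ of uniform after $O(r(\log r+\log\log n))$ steps, from any starting basis \citep{CGM21}.
A starting basis can be found in \cc{NC}.
Thus, unless $\cc{P}\subseteq\qRNC$, no \qRNC{} algorithm reproduces the distribution of the walk on a binary matroid after this nearly linear number of steps, even with total variation error $1/8$.

\appendix
\section{Circuit evaluation and convex hulls}\label{sec:hull}

Here we prove Proposition~\ref{prop:hull}.
The ingredients are standard.
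We build a public-coin interactive proof whose verifier uses polylogarithmic space, as in \citet{FL93}, and we merge several claims into one along a curve, following \citet{LFKN92}.
We then write the prover's problem as a linear program.
Related hardness results for linear programs are due to \citet{KRR16}.
We give the details because we need this particular form.

\begin{proof}[Proof of Proposition~\ref{prop:hull}]
  Consider a circuit with gates $1,\dots,L$, each of which is a Boolean constant or the NAND of two earlier gates.
  Let $v_t$ be the value of gate $t$.
  Deciding whether $v_L=1$ is complete for \cc{P} under logarithmic-space reductions \citep[see][]{GHR95}.

  Let $\ell=\lceil\log_2(L+1)\rceil$, and let $p$ be a prime with $8\ell L\le p\le16\ell L$.
  Write $\langle t\rangle\in\{0,1\}^\ell\subseteq\F_p^\ell$ for the binary expansion of $t$.
  Let $\chi_t$ be the multilinear polynomial that is $1$ at $\langle t\rangle$ and $0$ elsewhere on $\{0,1\}^\ell$.
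  For $0\le t\le L$, put
  \begin{align*}
    G_t=\sum_{i=1}^tv_i\chi_i.
  \end{align*}
  A \emph{claim} is a triple $\sigma=(t,w,\alpha)$ with $0\le t\le L$, $w\in\F_p^\ell$ and $\alpha\in\F_p$.
  It is \emph{true} if $G_t(w)=\alpha$.
  The claim $\sigma^*=(L,\langle L\rangle,1)$ is true exactly when $v_L=1$.

  Let $\sigma=(t,w,\alpha)$ with $t\ge1$.
  If gate $t$ is the NAND of gates $i$ and $i'$, let $C:\F_p\to\F_p^\ell$ be the curve of degree at most $2$ with $C(0)=w$, $C(1)=\langle i\rangle$ and $C(2)=\langle i'\rangle$.
  If gate $t$ is a constant, let $C$ be identically $w$.
  A \emph{reply} to $\sigma$ is a univariate polynomial $R$ over $\F_p$ of degree at most $2\ell$ such that
  \begin{align*}
    \alpha=R(0)+\chi_t(w)\cdot
    \begin{cases}
      1-R(1)R(2)&\text{if gate $t$ is a NAND gate};\\
      v_t&\text{if gate $t$ is a constant}.
    \end{cases}
  \end{align*}
  The polynomial $R^*=G_{t-1}\circ C$ has degree at most $2\ell$.
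  Since $G_t=G_{t-1}+v_t\chi_t$, it is a reply if and only if $\sigma$ is true.

  We now define a list of integer vectors whose coordinates are indexed by claims.
  Let $\mathbf{e}_\sigma$ denote the unit vectors.
  For each claim $\sigma$ with $t\ge1$ and each reply $R$ to it, the list contains
  \begin{align}\label{eqn:step-vector}
    g=\sum_{u\in\F_p}\mathbf{e}_{(t-1,\,C(u),\,R(u))}-p\,\mathbf{e}_\sigma.
  \end{align}
  The true claims with $t=0$ are those of the form $\sigma=(0,w,0)$.
  For each of them, the list contains
  \begin{align}\label{eqn:restart-vector}
    g=p\,\mathbf{e}_{\sigma^*}-p\,\mathbf{e}_\sigma.
  \end{align}
  All entries lie in $[-p,p]$.

  Suppose that $v_L=1$.
  Consider the Markov chain that moves from a true claim with $t\ge1$ to $(t-1,C(u),R^*(u))$ for a uniform $u\in\F_p$, and from a true claim with $t=0$ to $\sigma^*$.
  It stays in the set of true claims, so it has a stationary distribution on this set.
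  The stationarity equations say that the corresponding convex combination of the vectors \eqref{eqn:step-vector} and \eqref{eqn:restart-vector} is zero.

  Suppose that $v_L=0$, and define
  \begin{align*}
    \varphi(t,w,\alpha)=\mathbf{1}\left[(t,w,\alpha)\text{ is true}\right]+\frac{t}{2L}.
  \end{align*}
  We check that $\langle g,\varphi\rangle\le-1$ for every $g$ in the list.
  For \eqref{eqn:restart-vector}, the inner product is $-p/2$.
  For \eqref{eqn:step-vector} with $\sigma$ true, it is at most $-p/(2L)\le-4\ell$.
  If $\sigma$ is false, then $R\ne R^*$, so $R(u)=R^*(u)$ for at most $2\ell$ values of $u$.
  Only these values give true claims, and the inner product is at most $2\ell-p/(2L)\le-2\ell$.

  Finally, let $W=(L+1)p^{3\ell+2}$.
  This is at least the length of the list, at least $2p$, and at least $4$ times the number $(L+1)p^{\ell+1}$ of claims.
  Let the rows of $U$ be the vectors $(g,1,0,\dots,0)+p\mathbf{1}\in\mathbb{Z}^W$ for $g$ in the list, repeated as necessary to make $W$ rows.
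  Let $b=(\mathbf{0},1,0,\dots,0)+p\mathbf{1}$.
  If $v_L=1$, then $b$ is a convex combination of the rows, and the instance is inside.
  If $v_L=0$, take
  \begin{align*}
    z=\frac1W\Big(\varphi,\ 1,\ -1-\sum_\sigma\varphi(\sigma),\ 0,\dots,0\Big)\in[-1,1]^W.
  \end{align*}
  Its entries sum to zero, its product with each row is $(\langle g,\varphi\rangle+1)/W\le0$, and $\langle b,z\rangle=1/W$.
  So the instance is outside.

  Claims and replies have $O(\log^2L)$ bits, and they can be enumerated and checked in polylogarithmic space.
  Hence $(W,U,b)$ is computable in polylogarithmic space.
\end{proof}

\end{document}
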